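\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbf K}}
\newcommand{\W}{{\mathscr W}}
\newcommand{\eps}{{\epsilon}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title[Sums of symplectic Kloosterman sums]{Sums of symplectic Kloosterman sums and the Linnik--Selberg problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in every even degree $n$, the exact exponent of growth of smooth sums of symplectic Kloosterman sums over the matrix modulus. It equals $3n^2/4+n/2$, so the analogue of the Linnik--Selberg conjecture is false.
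\end{abstract}

\maketitle

\section{Introduction}

Weil's bound for a single Kloosterman sum $S(a,b;c)$ is best possible, but the sign of the sum varies with the modulus. Linnik \cite{Lin} and Selberg \cite{Se} conjectured that $\sum_{c\leq X}S(a,b;c)\ll X^{1+\eps}$ for fixed $ab\neq0$. This is square-root cancellation among the roughly $X^2$ roots of unity involved. Kuznetsov \cite{Ku} obtained the exponent $7/6+\eps$, and with a smooth cut-off his formula proves the conjecture. The corresponding problem has been studied for $\operatorname{SO}(n,1)$ in \cite{CLPS} and for $\SL_3(\Z)$ in \cite{BFG,Bu1,Bu2}. For Siegel modular forms, Kitaoka \cite{Ki} introduced Kloosterman sums whose modulus is a matrix, and these now govern the off-diagonal terms in moments of $L$-functions \cite{Bl,BD}. Individual sums are estimated in \cite{Ki,To} for degree two and in \cite{Fe} for general degree. For their sum over the modulus we know of no earlier bound beyond the termwise one.

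In this article we solve the smooth form of the problem in all even degrees. The answer is not square-root cancellation. For large degree, the size of the sum is roughly the number of its terms raised to the power $3/4$.

Let $G=\Sp_{2n}(\R)$ and $\Gamma=\Sp_{2n}(\Z)$, and let $\Gamma_\infty$ be the group of all $\left(\begin{smallmatrix}I&*\\0&I\end{smallmatrix}\right)\in\Gamma$. For symmetric half-integral $n$-by-$n$ matrices $Q,T$ and $C\in\Mat_n(\Z)$ with $\det C\neq0$, the symplectic Kloosterman sum is
\[
K(Q,T;C)=\sum e\big(\tr(AC^{-1}Q+C^{-1}DT)\big),
\]
where $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ runs over the classes in $\Gamma_\infty\backslash\Gamma/\Gamma_\infty$ with lower left block $C$. Write $|h|$ for the operator norm of a matrix and $\|h\|=|h|+|h^{-1}|$. Our weights belong to the Schwartz space $\W$ of $\GL_n(\R)$, that is, the Fr\'echet space of smooth functions for which all the norms
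\[
\|w\|_N=\max_{|\alpha|\leq N}\ \sup_h\ \|h\|^N|\partial^\alpha w(h)|
\]
are finite. It contains $C_c^\infty(\GL_n(\R))$. We put
\[
S_w(X)=\sum_{\det C\neq0}K(Q,T;C)\,w(C/X).
\]

\begin{thm}\label{main}
Let $n$ be even and $\det Q\det T\neq0$. For all $w\in\W$ and $X\geq2$ we have
\begin{equation}\label{upper}
S_w(X)\ll_{Q,T,w}X^{\frac{3n^2}{4}+\frac n2}(\log X)^L,
\end{equation}
where $L$ depends only on $n$. If $Q$ and $T$ are positive definite, the exponent is optimal: there is $w\in\W$ such that $S_w(X)\ll X^\theta$ holds for no $\theta<\frac{3n^2}{4}+\frac n2$.
\end{thm}

The sum $S_w(X)$ contains about $X^{n^2+n}$ roots of unity, so square-root cancellation fails by the factor $X^{n^2/4}$. On the other hand, if $C$ has elementary divisors $1,\dots,1,c$, then $K(Q,T;C)$ is a classical Kloosterman sum modulo $c$. For these moduli Weil's bound saves only $X^{n/2}$, while \eqref{upper} saves $X^{n^2/4+n/2}$. For $n=2$, the trivial bound, Kitaoka's bound, Theorem \ref{main} and square-root cancellation correspond to the exponents $6$, $5$, $4$ and $3$. For odd $n$ we prove an upper bound but do not determine the exponent, see Remark \ref{odd}.

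As in the work of Selberg, Goldfeld and Sarnak \cite{GS} and Cogdell and Piatetski-Shapiro \cite{CPS}, we express $S_w(X)$ through inner products of Poincar\'e series. These are matrix coefficients of $L^2(\Gamma\backslash G)$. The estimates that hold for all representations without invariant vectors \cite{Ho,Li,Oh} would give the exponent $n^2$, which is sufficient only for $n=2$. However, our Poincar\'e series generate a representation that is non-singular in the sense of Howe \cite{Ho}, see Section \ref{sec:rep}, and such representations decay much faster. For $g\in G$, let $1\leq a_1\leq\dots\leq a_n$ be the $n$ largest singular values of $g$.

\begin{thm}\label{decay}
Let $n$ be even and let $\pi$ be a non-singular unitary representation of $G$. For all smooth vectors $v,v'$ we have
\[
\langle\pi(g)v,v'\rangle\ll_{v,v'}(\log 2a_n)^L\prod_{j=1}^n a_j^{-\lceil j/2\rceil}.
\]
In particular, these coefficients lie in $L^{4+\eps}(G)$.
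\end{thm}

The closest earlier result is due to Duke, Howe and Li \cite{DHL}, whose bounds for Hecke eigenvalues rest on the integrability exponent $4+\eps$ when $n$ is a power of two and $6+\eps$ for general $n\geq2$. We use their idea of restricting $\pi$ to a product of two smaller symplectic groups, on each of which a Weil representation splits off. We carry a vector of decay rates through the induction in place of a single exponent. This is made possible by Cowling's refinement \cite{Co} of the theorem of Cowling, Haagerup and Howe \cite{CHH}.

The lower bound in Theorem \ref{main} comes from the Siegel Eisenstein series on the unitary axis, and the task is to show that nothing cancels its contribution. There are two obstacles. First, spectral projectors move our test functions out of the open Bruhat cell, where the link with $S_w(X)$ is lost. For definite $Q$ and $T$ we show that the boundary of the cell is negligible, which is a quantitative counterpart of the Bruhat theory in \cite{Wa}. Secondly, Theorem \ref{decay} allows the remaining spectrum to be larger by a power of $\log X$. We remove it by projectors that become sharper as $X$ grows.

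The lower bound carries over to sharp cut-offs. By a box we mean a product of $n^2$ intervals in $\Mat_n(\R)$.

\begin{cor}\label{boxes}
Let $n$ be even, let $Q,T$ be positive definite, and let $0<\theta<\frac{3n^2}{4}+\frac n2$ and $\eps>0$. There are arbitrarily large $X$ and boxes $\mathcal B$, consisting of matrices with all singular values in $[X^{1-\eps},X^{1+\eps}]$, such that
\[
\Big|\sum_{C\in\mathcal B\cap\Mat_n(\Z)}K(Q,T;C)\Big|>X^\theta.
\]
\end{cor}

The upper bound continues the analogue of Selberg's Kloosterman zeta function.

\begin{cor}\label{zeta}
Let $n$ be even and $\det Q\det T\neq0$, and let $w_0$ be smooth and compactly supported on $\{h:|\det h|=1\}$. Then
\[
Z(s)=\sum_{\det C\neq0}\frac{K(Q,T;C)}{|\det C|^s}\,w_0\Big(\frac{C}{|\det C|^{1/n}}\Big)
\]
extends holomorphically to $\Re s>\frac{3n}{4}+\frac12$.
\end{cor}

\textit{Notation and conventions.} We set $\varrho=n(n+1)/2$ and $\K=G\cap\operatorname{O}(2n)$. The right regular action of $G$ is denoted by $R$. For $x,y\in\Sym_n(\R)$ and $h\in\GL_n(\R)$ let
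\begin{gather*}
u(x)=\begin{pmatrix}I&x\\0&I\end{pmatrix},\qquad
\bar u(y)=\begin{pmatrix}I&0\\y&I\end{pmatrix},\\
m(h)=\begin{pmatrix}h^{-\top}&0\\0&h\end{pmatrix},\qquad
\iota(h)=\begin{pmatrix}0&-h^{-\top}\\h&0\end{pmatrix}.
\end{gather*}
Let $U$ be the group of all $u(x)$, and put $g_X=\iota(XI)$. If $g\in G$ has bottom row $(C,D)$, we write $\Delta(g)=CC^\top+DD^\top$. This matrix is positive definite. Implied constants may depend on $n$, $Q$, $T$ and $\eps$.

\section{Non-singular representations and the Weil representation}\label{sec:rep}

In this section $n\geq1$ is arbitrary. Let $G_n$ be the metaplectic double cover of $\Sp_{2n}(\R)$ and let $\K_n$ be the inverse image of $\K$. We regard functions on $G$ and representations of $G$ as living on $G_n$. All representations are unitary and act on separable spaces.

For a positive definite matrix $\Delta$, define $b_j(\Delta)>0$ by requiring that $(b_1\cdots b_j)^2$ be the $j$-th leading principal minor. The spherical function with parameter $\lambda\in\C^n$ is
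\begin{equation}\label{sph}
\varphi_\lambda(g)=\int_\K\prod_{j=1}^n b_j(\Delta(kg))^{\lambda_j+j-n-1}\,dk.
\end{equation}
It is invariant under the Weyl group, which acts on $\lambda$ by signed permutations. Call $\nu\in\R^n$ dominant if $0\leq\nu_1\leq\dots\leq\nu_n$. For dominant $\nu$ we have Harish-Chandra's estimates
\begin{equation}\label{HC}
\prod_j a_j^{\nu_j-j}\ll_\nu\varphi_\nu(g)\ll(\log2a_n)^L\prod_j a_j^{\nu_j-j},
\end{equation}
cf.\ \cite[Ch.\ VII, \S8]{Kn}. We say that a representation $\pi$ of $G_n$ has \emph{type} $\nu$ if the vectors $v$ satisfying
\begin{equation}\label{type}
\langle\pi(g)v,v\rangle\ll_{v,\eps}a_n^\eps\prod_j a_j^{\nu_j-j}\qquad\text{for all }\eps>0
\end{equation}
span a dense subspace. For an irreducible representation $\tau$ of $\K_n$, let $d_\tau$ be its dimension and $E_\tau$ the projection onto the $\tau$-isotypic vectors. The next lemma is a form of the results of \cite{CHH,Co}. We include the short proof.

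\begin{lemma}\label{CHH}
Let $\nu$ be dominant. Then $\pi$ has type $\nu$ if and only if
\begin{equation}\label{uniform}
\|E_\tau\pi(g)E_{\tau'}\|_{\mathrm{op}}\leq(d_\tau d_{\tau'})^2\varphi_\nu(g)
\end{equation}
for all $g,\tau,\tau'$. In particular, a direct integral of representations of type $\nu$ has type $\nu$.
\end{lemma}

\begin{proof}
By \eqref{HC}, the bound \eqref{uniform} implies \eqref{type} for all $\K_n$-finite vectors. Conversely, let $\pi$ have type $\nu$. Put $B=E_\tau\pi(g)E_{\tau'}$ and $d=(d_\tau d_{\tau'})^2$. Let $\beta_g$ be the bi-invariant probability measure on $\K_ng\K_n=\K_ng^{-1}\K_n$. Both $B$ and $B^*$ are obtained by integrating $\pi$ against a measure of absolute value at most $d\beta_g$. Let $v$ satisfy \eqref{type} and put $\nu'=\nu+(0,\dots,0,\eps)$. By \eqref{HC} and the functional equation of spherical functions,
\[
\langle(B^*B)^lv,v\rangle\ll_{v,\eps}d^{2l}\int\varphi_{\nu'}\,d\beta_g^{*2l}=\big(d\,\varphi_{\nu'}(g)\big)^{2l}
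\]
uniformly in $l\geq1$. Hence $v$ lies in the spectral subspace of $B^*B$ belonging to $[0,d^2\varphi_{\nu'}(g)^2]$. This subspace is closed, so it is the whole space. Now let $\eps\to0$.
\end{proof}

The group $U$ lifts uniquely to $G_n$, and its characters are $u(x)\mapsto e(\tr\Xi x)$ with $\Xi\in\Sym_n(\R)$. Thus $\pi|_U$ is given by a projection-valued measure on $\Sym_n(\R)$. We call $\pi$ \emph{non-singular} if the set $\{\det\Xi=0\}$ has measure zero. We say that $\pi$ has \emph{parity} $p\in\Z/2\Z$ if the non-trivial element of the kernel of $G_n\to G$ acts by $(-1)^p$.

Let $n=r+m$ with $r,m\geq1$. Any choice of $r$ of the $n$ pairs of symplectic coordinates gives an embedding $G_r\subset G_n$. For an invertible $M\in\Sym_m(\R)$, let $\omega_M$ be the associated Weil representation of $G_r$ on $L^2(\R^{m\times r})$. It has parity $m$. Its $\K_r$-finite vectors $\xi$ are Schwartz functions, and diagonal matrices act by normalized dilations. Therefore
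\begin{equation}\label{weil}
\langle\omega_M(g)\xi,\xi\rangle\ll_\xi(a_1\cdots a_r)^{-m/2}\qquad(g\in G_r).
\end{equation}
The following description goes back to Howe \cite{Ho}, see also \cite{DHL}.

\begin{lemma}\label{FJ}
Let $\pi$ be a non-singular representation of $G_n$ of parity $p$. Then $\pi|_{G_r}$ is a direct integral of representations $\omega_M\otimes\sigma_M$, where $\det M\neq0$ and $\sigma_M$ is a non-singular representation of $G_r$ of parity $p-m$.
\end{lemma}

\begin{proof}
We may assume that $G_r$ acts on the last $r$ pairs of coordinates. Let $H$ be the unipotent radical of the standard parabolic subgroup with Levi factor $\GL_m\times\Sp_{2r}$. The Jacobi group $J=G_r\ltimes H$ contains $U$, and the centre $\Sym_m(\R)$ of $H$ is central in $J$. Hence $\pi|_J$ is a direct integral of representations $\pi_M$ on which this centre acts by the character attached to $M\in\Sym_m(\R)$. Here $M$ is the upper left block of $\Xi$.

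The spectral measure of $\pi|_U$ is quasi-invariant under $\GL_n(\R)$ and is carried by the finitely many open orbits. It is therefore absolutely continuous, and so almost every $M$ is invertible. For such $M$, the Stone--von Neumann theorem gives $\pi_M=\omega_M\otimes\sigma_M$, where $\omega_M$ is extended to $J$ and $\sigma_M$ is a representation of $J/H=G_r$. Clearly $\sigma_M$ has parity $p-m$.

In the model of $\omega_M$ on functions of $B\in\R^{m\times r}$, the group $U$ acts through the characters $\left(\begin{smallmatrix}M&B\\B^\top&B^\top M^{-1}B\end{smallmatrix}\right)$. So it acts on $\pi_M$ through
\[
\Xi=\begin{pmatrix}M&B\\B^\top&B^\top M^{-1}B+\Xi'\end{pmatrix},
\]
where $\Xi'$ is the spectral variable of $\sigma_M$. Since $\det\Xi=\det M\det\Xi'$, almost every $\sigma_M$ is non-singular.
\end{proof}

\begin{lemma}\label{induction}
Let $\kappa\in\{n-1,n\}$ and let $\pi$ be a non-singular representation of $G_n$ of parity $\kappa$. Then $\pi$ has the dominant type $\nu$ given by
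\[
j-\nu_j=\min(\lceil j/2\rceil,\kappa/2).
\]
\end{lemma}

\begin{proof}
Let $n=1$. For $\kappa=0$ the claim only says that coefficients are bounded. For $\kappa=1$ we use the unitary dual of $G_1$ \cite{Pu,Ge}. An irreducible representation of odd parity is tempered, or a complementary series with parameter less than $1/2$, or an even Weil representation. All of these have type $1/2$, and Lemma \ref{CHH} gives the claim.

Let $n\geq2$, let $r\in\{\lfloor n/2\rfloor,\lceil n/2\rceil\}$ and put $m=n-r$. We apply the induction hypothesis to $\sigma_M$, with $\kappa-m\in\{r-1,r\}$ in place of $\kappa$. Together with \eqref{weil}, it shows that pure tensors of $\K_r$-finite vectors in $\omega_M\otimes\sigma_M$ have coefficients
\[
\ll a_r^\eps\prod_{j\leq r}a_j^{-\min(m/2+\lceil j/2\rceil,\ \kappa/2)}\leq a_r^\eps\prod_{j\leq r}a_j^{-\min(j,\ \kappa/2)}.
\]
Indeed, $m/2+\lceil j/2\rceil\geq j$ if $j\leq m$. The only other case is $j=r=m+1$, and then $m/2+\lceil j/2\rceil\geq n/2\geq\kappa/2$. By Lemmas \ref{CHH} and \ref{FJ},
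\begin{equation}\label{restricted}
\pi|_{G_r}\text{ has type }\big(\max(0,j-\kappa/2)\big)_{j\leq r}.
\end{equation}

Let $G'$ and $G''$ be the metaplectic groups acting on the pairs of coordinates with odd and even index, respectively. They commute, because they are connected and their images in $G$ commute. Let $a\in G_n$ lie over $\operatorname{diag}(a_1,\dots,a_n,a_1^{-1},\dots,a_n^{-1})$ and write $a=a'a''$ with $a'\in G'$ and $a''\in G''$. If $E_i'$ and $E_i''$ are isotypic projections for the maximal compact subgroups of $G'$ and $G''$, then
\[
E_1'E_1''\,\pi(a)\,E_2'E_2''=\big(E_1'\pi(a')E_2'\big)\big(E_1''\pi(a'')E_2''\big).
\]
The entry $a_j$ has position $\lceil j/2\rceil$ in the factor that contains it. By \eqref{restricted}, \eqref{uniform} and \eqref{HC}, the norm of this operator is
\[
\ll a_n^\eps\prod_{j\leq n}a_j^{-\min(\lceil j/2\rceil,\ \kappa/2)}.
\]
The $\K_n$-translates of a $\K_n$-finite vector lie in the sum of the images of finitely many $E'E''$. The Cartan decomposition now gives \eqref{type} for all such vectors.
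\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
Apply Lemma \ref{induction} with $\kappa=n$ and sum \eqref{uniform} over $\tau$ and $\tau'$. This is allowed because $\sum_\tau d_\tau^2\|E_\tau v\|<\infty$ for smooth $v$. The last assertion follows since $4\lceil j/2\rceil\geq2j$ and the Haar measure in Cartan coordinates is $\ll\prod_ja_j^{2j-1}da_j$.
\end{proof}

\section{Poincar\'e series and symplectic Kloosterman sums}

From now on $\det Q\det T\neq0$. A function $f$ on $G$ has \emph{index} $Q$ if $f(u(x)g)=e(\tr Qx)f(g)$. Its Poincar\'e series is
\[
P_f(g)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}f(\gamma g).
\]
Every $g\in G$ with bottom row $(C,D)$ can be written as
\begin{equation}\label{section}
g=u(x)\,\sigma(C,D),\qquad\sigma(C,D)=\begin{pmatrix}\Delta^{-1}D&-\Delta^{-1}C\\C&D\end{pmatrix},
\end{equation}
where $\Delta=\Delta(g)$ and $x=\Re(g\cdot iI)$ for the usual action on the Siegel upper half space. Uniformly in $g$, we have
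\begin{equation}\label{count}
\#\{\gamma\in\Gamma_\infty\backslash\Gamma:\ \|\Delta(\gamma g)\|\leq Y\}\ll Y^{2n^2}.
\end{equation}
Indeed, if the set is not empty, \eqref{section} allows us to replace $g$ by an element of $\Gamma g$ with $\|g\|\ll Y^{1/2}$. The bottom row of $\gamma$, which determines its class, then has entries $\ll Y$.

By Howe's theorem on rank \cite[\S2]{Ho}, in any unitary representation of $G$ the spectral subspace of $U$ belonging to $\{\det\Xi=0\}$ is $G$-invariant. Let $\mathcal H_0$ be this subspace of $L^2(\Gamma\backslash G)$. Its orthogonal complement $\mathcal H$ is a non-singular representation.

\begin{lemma}\label{nonsing}
If $f$ is continuous of index $Q$ and $P_{|f|}$ is bounded, then $P_f\in\mathcal H$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the differential operator with constant coefficients on $\Sym_n(\R)$ that multiplies $e(\tr\Xi x)$ by $\det\Xi$. Let $v\in\mathcal H_0$ be a smooth vector and $g\in G$. Since $R(g)v\in\mathcal H_0$, the operator $\mathcal D$ annihilates $x\mapsto R(u(x))R(g)v$. Evaluating at the identity, we see that it annihilates the periodic function $x\mapsto v(u(x)g)$. So the $Q$-th Fourier coefficient of this function vanishes, and unfolding gives $\langle P_f,v\rangle=0$. Smooth vectors are dense in $\mathcal H_0$.
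\end{proof}

The open cell $\{\det D\neq0\}$ has coordinates $g=u(x)m(h)\bar u(y)$, in which the bottom row is $(hy,h)$. We normalize the Haar measure by $dg=|\det h|^{n+1}dx\,dh\,dy$, where $dh$ is a Haar measure on $\GL_n(\R)$. Let $\mathscr F$ be the space of smooth functions $F(h,y)$ that vanish for $y$ outside a compact set and whose partial derivatives of every order are $O_N(\|h\|^{-N})$ for all $N$. To $F\in\mathscr F$ we attach the function of index $Q$ that is given on the cell by
\[
f(u(x)m(h)\bar u(y))=e(\tr Qx)F(h,y)
\]
and is zero elsewhere. Its support does not meet the boundary of the cell, and $\|\Delta(g)\|\asymp\|h\|^2$ on it. In these coordinates, left-invariant vector fields have coefficients that are polynomials in $h$, $h^{-1}$ and $y$, so they preserve this class of functions. By \eqref{count}, the series $P_f$ and all its derivatives converge absolutely and are bounded. Hence $P_f$ is a smooth vector in $\mathcal H$.

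Since $g_X^{-1}=-g_X$ and $-I\in\Gamma$, the operator $R(g_X)$ on $L^2(\Gamma\backslash G)$ equals $R(g_X^{-1})$ and is self-adjoint.

\begin{lemma}\label{formula}
Let $F_1,F_2\in\mathscr F$ be supported in $|y|\leq X/2$, and let $f_1,f_2$ be the attached functions of index $Q$ and $T$. Then
\[
\langle R(g_X)P_{f_1},P_{f_2}\rangle=X^{-2\varrho}S_{W_X}(X),
\]
where $W_X\in\W$ is given by
\[
W_X(c)=\iiint F_1(h_1,y_1)\overline{F_2(h_2,y_2)}\,e(X^{-2}\Phi)\,\frac{dh_2\,dy_1\,dy_2}{|\det E|^{n+1}}
\]
with $E=I+X^{-2}y_1y_2$, $h_1=c\,h_2^{-\top}E^{-1}$ and
\[
\Phi=\tr\big(Th_2^{-\top}E^{-1}y_1h_2^{-1}-Qh_1^{-\top}y_2E^{-1}h_1^{-1}\big).
\]
\end{lemma}

\begin{proof}
Unfolding $P_{f_2}$ turns the inner product into
\[
\int_{\Gamma_\infty\backslash G}\ \sum_{\gamma\in\Gamma_\infty\backslash\Gamma}f_1(\gamma gg_X^{-1})\overline{f_2(g)}\,dg.
\]
In a non-zero term we have $\gamma gg_X^{-1}=u(x_1)m(h_1)\bar u(y_1)$ and $g=u(x_2)m(h_2)\bar u(y_2)$ with $|y_i|\leq X/2$. In particular $|E-I|\leq1/4$. Matrix multiplication gives
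\[
\bar u(y_1)\,g_X\,\bar u(-y_2)=u(X^{-2}y_2E^{-1})\,\iota(XE)\,u(-X^{-2}E^{-1}y_1).
\]
Hence the lower left block $C$ of $\gamma$ is invertible. Comparing with the decomposition $\gamma=u(AC^{-1})\iota(C)u(C^{-1}D)$, we find $C=Xh_1Eh_2^\top$ and
\begin{align*}
x_1&=AC^{-1}-X^{-2}h_1^{-\top}y_2E^{-1}h_1^{-1},\\
-x_2&=C^{-1}D+X^{-2}h_2^{-\top}E^{-1}y_1h_2^{-1}.
\end{align*}
It follows that
\[
\tr(Qx_1-Tx_2)=\tr(AC^{-1}Q+C^{-1}DT)+X^{-2}\Phi.
\]

The group $\Gamma_\infty$ acts freely from the right on the classes with $\det C\neq0$. So we may sum over double cosets and integrate over all of $G$. For fixed $\gamma,h_2,y_2$, the formulas above give a bijection between the relevant $x_2$ and $y_1$. The differential of $y_1\mapsto E^{-1}y_1$ is $z\mapsto E^{-1}zE^{-\top}$, and therefore
\[
dx_2=X^{-2\varrho}\,|\det h_2\det E|^{-n-1}\,dy_1.
\]
This proves the formula. Finally, $\|c\|\ll\|h_1\|\|h_2\|$, and differentiation in $c$ only produces powers of $\|h_1\|$ and $\|h_2\|$. Hence $W_X\in\W$.
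\end{proof}

For the lower bound we need to pass in the opposite direction, from $S_w(X)$ to functions that are not supported in the open cell. A family of smooth functions $f$ of a fixed index, depending on $X\to\infty$, is called \emph{tame} if $\|\Delta(g)\|\leq X^{o(1)}$ on its support and each fixed left-invariant derivative of $f$, including $f$ itself, is bounded by $X^{o(1)}$.

\begin{lemma}\label{converse}
Let $Q,T$ be positive definite, and suppose that $S_w(X)\ll_wX^\theta$ for all $w\in\W$. If $f_1$ and $f_2$ are tame families of index $Q$ and $T$, then
\[
\langle R(g_X)P_{f_1},P_{f_2}\rangle\ll X^{\theta-2\varrho+\eps}.
\]
\end{lemma}

\begin{proof}
By the Banach--Steinhaus theorem there is $N$ such that $S_w(X)\ll\|w\|_NX^\theta$ uniformly in $w$. Fix $0<\delta<1/(2n)$ and put $\eta=X^{-\delta}$. Choose $\chi\in C_c^\infty((-2,2))$ with $\chi=1$ on $[-1,1]$, and split
\[
f_i=f_i'+f_i'',\qquad f_i''(g)=\chi(\eta^{-n}\det D)f_i(g).
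\]
Left-invariant derivatives of order $l$ of these pieces are $\ll X^{n\delta l+o(1)}$. By \eqref{count} the same holds for their Poincar\'e series.

The functions $f_i'$ are attached to functions $F_i\in\mathscr F$ with support in $\|h\|,|y|\leq X^{n\delta+o(1)}$ and with partial derivatives of order $l$ bounded by $X^{O_l(\delta)}$. So Lemma \ref{formula} applies for large $X$, with $\|W_X\|_N\ll X^{O_N(\delta)}$. We obtain
\[
\langle R(g_X)P_{f_1'},P_{f_2'}\rangle\ll X^{\theta-2\varrho+O_N(\delta)}.
\]
Since $\delta$ is arbitrarily small, it remains to show that
\[
\langle P_{f_1''},R(g_X)P_{f_2}\rangle\qquad\text{and}\qquad\langle P_{f_2''},R(g_X)P_{f_1'}\rangle
\]
are smaller than any power of $X$. We treat the first expression; the same argument applies to the second. Put $v=P_{f_2}$ and $\Psi(g)=\tr(Q\,\Re(g\cdot iI))$. By unfolding and \eqref{section}, the expression equals
\begin{equation}\label{boundary}
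\int_{\Gamma_\infty\backslash G}e(\Psi(g))\,\chi(\eta^{-n}\det D)\,f_1(\sigma(C,D))\,\overline{v(gg_X)}\,dg.
\end{equation}
The integrand has compact support of volume at most $X^{o(1)}$.

We integrate by parts along the flow
\[
g\mapsto g\,\bar u(sy_D),\qquad y_D=\eta^2(\eta^2I+D^\top D)^{-1},\qquad s\in\R.
\]
It sends the bottom row $(C,D)$ to $(C+sDy_D,D)$. In particular it fixes $D$ and acts by a translation on each coset of the group $\{\bar u(y)\}$, so it preserves the measure. Let $\partial$ be its generator. We have
\[
0<y_D\leq I,\qquad|Dy_D|\leq\eta,\qquad|Dy_DD^\top|\leq\eta^2.
\]
On the support of the integrand, $D$ has a singular value at most $2\eta$, and hence $|y_D|\geq1/5$.

The factor $\chi$ is constant along the flow. The bound for $Dy_D$ and the chain rule give $\partial^lf_1(\sigma(C,D))\ll\eta^lX^{o(1)}$. From $\bar u(y)g_X=g_Xu(-X^{-2}y)$ we get
\[
\partial^lv(gg_X)\ll X^{(n\delta-2)l+o(1)}\ll\eta^lX^{o(1)}.
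\]

It remains to examine the phase. The curve $\bar u(sy_D)\cdot iI$ has velocity $y_D$ at $s=0$. The differential of $g$ at $iI$ is $z\mapsto V^{-\top}zV^{-1}$ with $V=D+iC$. Since $V\overline V^\top=\Delta$, it follows that
\[
\partial\Psi=\tr\Big(\Delta^{-1}Q\Delta^{-1}\big(Dy_DD^\top-Cy_DC^\top\big)\Big).
\]
Thus $\partial^{l+1}\Psi\ll\eta^lX^{o(1)}$. If $\xi$ is a real unit eigenvector for the largest eigenvalue of $y_D$, then
\[
\tr(Cy_DC^\top)+\tr(Dy_DD^\top)\geq\tfrac15|V\xi|^2\geq\tfrac15|\Delta^{-1}|^{-1}\geq X^{-o(1)}.
\]
The matrix $Dy_DD^\top$ is $O(\eta^2)$, the matrix $Cy_DC^\top$ is positive semi-definite, and $Q$ is positive definite. Therefore $-\partial\Psi\geq X^{-o(1)}$. After $l$ integrations by parts, \eqref{boundary} is $\ll\eta^lX^{o(1)}$, and $l$ is arbitrary.
\end{proof}

\section{Spherical functions and the Siegel Eisenstein series}

In this section $n=2r$ is even. For $\lambda\in\C^n$ write $\Sigma(\lambda)=\lambda_1+\dots+\lambda_n$, and let
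\[
\mathcal V=\{\lambda\in\C^n:\ \Re\lambda_j>1/4\text{ for all }j\}.
\]
We need Harish-Chandra's limit formula along the singular ray $g_X$, together with a uniform majorant.

\begin{lemma}\label{limit}
The functions $c_X(\lambda)=X^{\varrho-\Sigma(\lambda)}\varphi_\lambda(g_X)$ are bounded uniformly in $\lambda\in\mathcal V$ and $X\geq1$. As $X\to\infty$, they converge pointwise to a holomorphic function $c$ on $\mathcal V$ that is positive at real points.
\end{lemma}

\begin{proof}
If $k\in\K$ has bottom row $(C,D)$, then $\Delta(kg_X)=X^2\Delta_X$, where
\[
DD^\top\leq\Delta_X=DD^\top+X^{-4}CC^\top\leq I.
\]
We replace $k$ by $m(o)k$ in \eqref{sph} and average over $o\in\operatorname{O}(n)$. This gives
\begin{equation}\label{cX}
c_X(\lambda)=\int_\K\Big(\int_{\operatorname{O}(n)}\prod_jb_j(o\Delta_Xo^\top)^{\lambda_j+j-n-1}\,do\Big)\,dk.
\end{equation}
All the $b_j$ are at most $1$. So the inner integral is bounded in absolute value by its value at $\lambda=(1/4,\dots,1/4)$. That value is $(\det\Delta_X)^{1/8-(n+1)/4}$ times Harish-Chandra's basic spherical function of $\GL_n(\R)$ at $\Delta_X^{1/2}$.

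Let $s_1\leq\dots\leq s_n$ and $d_1\leq\dots\leq d_n$ be the singular values of $\Delta_X^{1/2}$ and $D$, so that $d_j\leq s_j\leq1$. The basic spherical function is $\ll s_1^{-\eps}\prod_js_j^{(n+1)/2-j}$. Hence the inner integral is
\[
\ll\prod_js_j^{1/8-j}\leq\prod_jd_j^{1/8-j}.
\]
Write the unitary matrix $D+iC$ as $o_1\operatorname{diag}(e^{i\vartheta_j})o_2$ with $o_1,o_2\in\operatorname{O}(n)$ and $d_j=|\cos\vartheta_j|$. By the integration formula for $\operatorname{U}(n)/\operatorname{O}(n)$, the angles have density proportional to
\[
\prod_{i<j}|\sin(\vartheta_i-\vartheta_j)|\leq\prod_{i<j}(d_i+d_j)\ll\prod_jd_j^{j-1}.
\]
Since $|\cos\vartheta|^{-7/8}$ is integrable, our majorant is integrable over $\K$. The inner integral in \eqref{cX} converges as $X\to\infty$ whenever $\det D\neq0$. All assertions now follow by dominated convergence.
\end{proof}

Let $\Omega$ be the set of Weyl group orbits of those $\lambda$ for which $\varphi_\lambda$ is positive definite. It is locally compact. For a compactly supported bi-$\K$-invariant function or measure $\beta$, put $\widehat\beta(\lambda)=\int\varphi_\lambda\,d\beta$. If $\beta$ is real, then $\widehat\beta$ is real on $\Omega$. By the Stone--Weierstrass theorem, the transforms of the functions in $C_c^\infty(\K\backslash G/\K)$ are dense in $C_0(\Omega)$.

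Two $\K$-invariant vectors $v_1,v_2\in\mathcal H$ have a spectral measure $\mu$. This is the finite complex measure on $\Omega$ with
\[
\langle R(\beta)v_1,v_2\rangle=\int_\Omega\widehat\beta\,d\mu.
\]
We apply Lemmas \ref{CHH} and \ref{induction} to $\mathcal H$, with $\tau$ and $\tau'$ trivial. Since $\sum_j\lceil j/2\rceil=r^2+r=\varrho-r^2$, we get
\begin{equation}\label{support}
\varphi_\lambda(g_X)\ll X^{r^2-\varrho}(\log X)^L\qquad\text{uniformly for }\lambda\in\supp\mu,\ X\geq2.
\end{equation}
The exponent is attained on the curve
\[
\lambda(t)=\big(\tfrac12+it,\ \tfrac12-it,\ \tfrac32+it,\ \tfrac32-it,\ \dots,\ r-\tfrac12+it,\ r-\tfrac12-it\big),\qquad t\in\R,
\]
which lies in $\mathcal V$ and satisfies $\Sigma(\lambda(t))=r^2$.

\begin{lemma}\label{Eis}
Let $Q,T$ be positive definite. There are smooth right $\K$-invariant functions $f_1,f_2$ of index $Q,T$, compactly supported modulo $U$, such that the spectral measure of $P_{f_1},P_{f_2}$ has a non-zero non-atomic part on the curve $\lambda(t)$.
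\end{lemma}

\begin{proof}
By Langlands' spectral decomposition \cite{La}, $L^2(\Gamma\backslash G/\K)$ is the sum of a discrete part and of countably many families of Eisenstein series. A family is induced from a square-integrable eigenfunction $\phi$ on the Levi factor of a proper parabolic subgroup. Its parameters fill the affine space $\lambda_\phi+i\mathfrak a^*$, equipped with Lebesgue measure, where $\mathfrak a$ is the Lie algebra of the split centre of the Levi factor.

The discrete part contributes only atoms. A family gives measure zero to our curve unless $\lambda_\phi+i\mathfrak a^*$ is a line that is conjugate under the Weyl group to $\lambda(\R)$, and hence to
\[
\big\{(j-\tfrac{n+1}2+it)_{j\leq n}:\ t\in\R\big\}.
\]
The direction of this line forces the Levi factor to be $\GL_n$. Then $\lambda_\phi$ is a permutation of $(j-\frac{n+1}2)_j$, which is the parameter of the constant function. So $\phi$ is harmonic and square-integrable, and therefore constant. There is only one $\Gamma$-class of parabolic subgroups of this type. Consequently the non-atomic part of the spectral measure on the curve is a positive multiple of
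\[
\langle P_{f_1},\mathcal E_t\rangle\langle\mathcal E_t,P_{f_2}\rangle\,dt\qquad(t>0).
\]
Here $\mathcal E_t$ is the value at $s=\frac{n+1}4+\frac{it}2$ of the Siegel Eisenstein series $\sum\det\Delta(\gamma g)^{-s}$, in which $\gamma$ runs over $\Gamma$ modulo the subgroup with $C=0$. Both factors are real analytic in $t$, so it suffices to choose $f_1$ and $f_2$ such that neither vanishes identically.

By unfolding, such an $f_1$ exists as soon as the $Q$-th Fourier coefficient of the Eisenstein series is not identically zero as a meromorphic function of $s$. For large real $s$, its value at the point $iyI$ of the Siegel upper half space is
\[
b(Q,s)\,y^{ns}\int_{\Sym_n(\R)}|\det(x+iyI)|^{-2s}e(-\tr Qx)\,dx,
\]
where $b(Q,s)$ is the Siegel series, cf.\ \cite[\S18]{Ma}. This is a Dirichlet series with first coefficient $1$, so it is non-zero for large $s$. The substitution $x\mapsto yx$ shows that the integral is non-zero for small $y>0$. The same reasoning applies to $T$.
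\end{proof}

\section{Proof of Theorem \ref{main}}

Let $n=2r$ and $\theta_0=\varrho+r^2=\frac{3n^2}4+\frac n2$. We begin with the upper bound. The group $\GL_n(\R)$ acts smoothly on $\W$ by right translation. By the theorem of Dixmier and Malliavin \cite{DM}, every element of $\W$ is therefore a finite sum of functions
\[
w(c)=\int w_1(c\,h^{-\top})\overline{w_2(h)}\,dh,\qquad w_1\in\W,\quad w_2\in C_c^\infty(\GL_n(\R)).
\]
For such $w$, put $F_i(h,y)=w_i(h)\psi(y)$, where $\psi\in C_c^\infty(\Sym_n(\R))$ has integral $1$. If we replace $X^{-2}$ by $0$ in the weight $W_X$ of Lemma \ref{formula}, we obtain $w$. The mean value theorem in this parameter shows that $w_X=X^2(w-W_X)$ stays in a bounded subset of $\W$ as $X\to\infty$. By Lemma \ref{formula} and Theorem \ref{decay}, applied to $\mathcal H$,
\begin{equation}\label{iterate}
\begin{split}
S_w(X)&=X^{2\varrho}\langle R(g_X)P_{f_1},P_{f_2}\rangle+X^{-2}S_{w_X}(X)\\
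&\ll X^{\theta_0}(\log X)^L+X^{-2}|S_{w_X}(X)|.
\end{split}
\end{equation}

Call $\theta$ \emph{admissible} if $S_w(X)\ll_wX^\theta$ for all $w\in\W$. The trivial bound $|K(Q,T;C)|\leq|\det C|^\varrho$ shows that admissible exponents exist. If $\theta$ is admissible, the bound is uniform on bounded subsets of $\W$ by the Banach--Steinhaus theorem. Then $\max(\theta_0+1,\theta-2)$ is admissible by \eqref{iterate}. After finitely many steps we see that $\theta_0+1$ is admissible, and one more application of \eqref{iterate} proves \eqref{upper}.

We turn to the lower bound. Let $Q,T$ be positive definite and suppose that some $\theta<\theta_0$ is admissible. Take $f_1,f_2$ from Lemma \ref{Eis}. Their Poincar\'e series lie in $\mathcal H$ by Lemma \ref{nonsing}; let $\mu$ be their spectral measure.

Let $\Omega_1\subset\Omega$ be the open set of orbits that have a representative $\lambda\in\mathcal V$ with $c(\lambda)\neq0$. This representative is unique up to permutation, so $\Sigma$, $c_X$ and $c$ are functions on $\Omega_1$. Comparing Lemma \ref{limit} with \eqref{support}, we find
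\begin{equation}\label{edge}
\Re\,\Sigma(\lambda)\leq r^2\qquad\text{for }\lambda\in\Omega_1\cap\supp\mu.
\end{equation}
Put $\Omega_2=\{\lambda\in\Omega_1:\Sigma(\lambda)=r^2\}$. The function $c(\lambda(t))$ is real analytic and positive at $t=0$. Hence $\lambda(t)\in\Omega_2$ for all but countably many $t$, and $\mu|_{\Omega_2}\neq0$ by Lemma \ref{Eis}. We reach a contradiction by showing that $\mu|_{\Omega_2}$ vanishes near each point $\lambda_0\in\Omega_2$.

Choose a real $\beta\in C_c^\infty(\K\backslash G/\K)$ with $\widehat\beta(\lambda_0)>1/2$ and $|\widehat\beta|<1/4$ on $\Omega\setminus\Omega_1$. Let $b$ be a smooth function on $\R$ that vanishes on $(-\infty,1/4]$ and equals $1$ on $[1/2,\infty)$. Then $b(\widehat\beta)$ vanishes outside $\Omega_1$ and equals $1$ near $\lambda_0$. Expand $b$ in Chebyshev polynomials on a compact interval containing $\widehat\beta(\Omega)$, and let $p$ be the partial sum of degree $J=\lfloor\sqrt{\log X}\rfloor$. The coefficients of $p$ are $\ll e^{O(J)}$, and $b-p\ll_NJ^{-N}$ on the interval for every $N$.

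Fix any $\alpha\in C_c^\infty(\K\backslash G/\K)$ and put
\[
f=p(R(\beta))R(\alpha)f_1.
\]
Each application of $R(\beta)$ multiplies the supremum of a function, and the size of $\|\Delta(g)\|$ on its support, by at most a constant. Derivatives can be moved onto the outermost convolution factor. Since $e^{O(J)}=X^{o(1)}$, the family $f$ is tame. Right convolution commutes with forming Poincar\'e series, so Lemma \ref{converse} gives
\[
\int_\Omega p(\widehat\beta)\,\widehat\alpha\,\varphi_\lambda(g_X)\,d\mu=\langle R(g_X)P_f,P_{f_2}\rangle\ll X^{\theta-2\varrho+\eps}=o(X^{r^2-\varrho})
\]
for small $\eps$. By \eqref{support}, replacing $p$ by $b$ changes the integral by
\[
O_N\big(J^{-N}X^{r^2-\varrho}(\log X)^L\big),
\]
which is also $o(X^{r^2-\varrho})$ once $N>2L$. Thus
\[
\lim_{X\to\infty}\int_{\Omega_1}b(\widehat\beta)\,\widehat\alpha\,c_X(\lambda)\,X^{\Sigma(\lambda)-r^2}\,d\mu=0.
\]

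By \eqref{edge}, Lemma \ref{limit} and dominated convergence, we may replace $c_X$ by $c$. Now average over $\log X\in[Y,2Y]$ and let $Y\to\infty$. For $\Re z\leq0$ the average of $X^z$ is bounded by $1$, and it tends to $0$ unless $z=0$. A second application of dominated convergence yields
\[
\int_{\Omega_2}b(\widehat\beta)\,\widehat\alpha\,c\,d\mu=0.
\]
The functions $\widehat\alpha$ are dense in $C_0(\Omega)$, and $c$ has no zeros on $\Omega_2$. Hence $\mu|_{\Omega_2}$ vanishes near $\lambda_0$, which is the desired contradiction.

We have shown that for each $\theta<\theta_0$, the weights with $S_w(X)\ll X^\theta$ form a proper subspace of $\W$. This subspace is a countable union of closed sets without interior points. By Baire's theorem, some $w$ lies outside the subspaces belonging to $\theta=\theta_0-1/l$ for all $l\geq1$. This completes the proof of Theorem \ref{main}. \qed

\begin{rem}\label{odd}
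The proof of the upper bound used that $n$ is even only through Theorem \ref{decay}. For odd $n$, Lemma \ref{induction} with $\kappa=n-1$ gives \eqref{upper} with the exponent $\frac{3n^2}4+\frac n2+\frac34$. We do not claim that this is optimal. Both upper bounds remain true for the sum over $C\equiv0\pmod q$ with $q$ fixed, since their proof applies unchanged to the subgroup of $\Gamma$ defined by this congruence.
\end{rem}

\begin{proof}[Proof of Corollary \ref{boxes}]
Suppose that for all large $X$, every such box sum is at most $X^\theta$. By a Whitney decomposition, $\GL_n(\R)$ is a disjoint union of half-open cubes of side at most $1$, on each of which $\|h\|$ varies by a bounded factor and the side is $\gg\|h\|^{-1}$. Let $w\in\W$, and split $S_w(X)$ according to the cube that contains $C/X$. If $\|h\|\leq X^\eps$ on a cube, partial summation bounds its contribution by $O(X^\theta)$ times the $C^{n^2}$-norm of $w$ on that cube. These norms have a finite sum. On the other cubes $\|h\|\gg X^\eps$, and together they contribute $O(1)$ by the trivial bound. So $\theta$ is admissible, contrary to Theorem \ref{main}.
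\end{proof}

\begin{proof}[Proof of Corollary \ref{zeta}]
For $\psi\in C_c^\infty((0,\infty))$, put
\[
w(h)=w_0(h/|\det h|^{1/n})\,\psi(|\det h|).
\]
For large $\Re s$ we have
\[
\int_0^\infty S_w(Y^{1/n})\,Y^{-s}\,\frac{dY}Y=Z(s)\int_0^\infty\psi(t)\,t^s\,\frac{dt}t.
\]
The integrand on the left vanishes for small $Y$, so by \eqref{upper} the left side is holomorphic for $\Re s>\theta_0/n$. For any given $s$ we can choose $\psi$ such that the last integral is non-zero.
\end{proof}

\end{document}
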